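\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newenvironment{statement}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Arbitrary Asymptotic Profiles for the}\\[2mm]
{\LARGE\bf Conformal Scalar Curvature Equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We determine the possible asymptotic profiles of positive solutions of
$$\Delta u+Ku^{\frac{n+2}{n-2}}=0$$
at an isolated singularity. For $n\ge7$, every positive continuous supersolution of the equation with $K\equiv1$ is the profile, in the mean, of a solution with $K\in C^\infty(\R^n)$ arbitrarily close to one. The blow-up limits of a single solution can fill the set of all supersolutions. For $3\le n\le6$ the same is true with H\"older coefficients of every order below $(n-2)/2$. This is sharp: at the order $(n-2)/2$, every blow-up limit is zero, a standard bubble or a Delaunay--Fowler solution. The constructions come from an $h$-principle for the equation which holds in every open set.
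\end{abstract}

\noindent KEY WORDS: scalar curvature, isolated singularity, blow-up, $h$-principle, obstacle problem.\\
2020 AMS MS CLASSIFICATIONS: Primary 35J60; Secondary 35B44, 53C21.

\section*{1. \ Introduction}

We find, in terms of the dimension and the regularity of $K$, which asymptotic profiles can occur at an isolated singularity of a positive solution of
\begin{equation}
\Delta u+Ku^p=0,\qquad p=\frac{n+2}{n-2},\quad n\ge3.\tag{1.1}
\end{equation}
Up to a dimensional factor, $K$ is the scalar curvature of the metric $u^{4/(n-2)}|dx|^2$. Throughout, $m=(n-2)/2$.

For $K\equiv1$ the answer is due to Caffarelli, Gidas and Spruck \cite{CGS}, with refinements in \cite{KMPS}. The positive solutions on $\R^n\setminus\{0\}$ are the standard bubbles and the radial Delaunay--Fowler solutions. Every non-removable isolated singularity is asymptotic to one of the latter. In particular it has {\it slow decay}:
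\begin{equation}
u(x)\le C|x|^{-m}\qquad\text{near }0.\tag{1.2}
\end{equation}

Chen and Lin \cite{CL1,CL2,Lin}, Zhang \cite{Z}, and Taliaferro and Zhang \cite{TZ2} extend this theory under regularity and flatness conditions on $K$. Lin \cite{Lin} conjectured that H\"older continuity suffices for (1.2). On the other side, (1.2) can fail when $K$ is merely pinched \cite{T1} or continuous \cite{TZ1}. Leung \cite{Leung} disproves the conjecture for $n\ge5$ with a Lipschitz coefficient. Examples with $K\in C^1$ are given by Taliaferro \cite{T2} for $n\ge6$, and recently by Du, Yang and Yang \cite{DYY} for $n=5$. For constant curvature on a curved background, the theorem of \cite{CGS} is now known to hold exactly when $n\le29$ \cite{HJWXZ}.

These counterexamples to (1.2) consist of thin peaks, inserted one at a time. Leung's solution, for instance, equals a standard bubble outside a set of small measure. They leave open whether the description in \cite{CGS} remains true {\it in the mean}. To make the question precise, let $K$ be continuous at $0$ with $K(0)=1$. A {\it blow-up limit} of $u$ is a limit in $L^1_{loc}(\R^n\setminus\{0\})$ of the functions $\rho^mu(\rho x)$ along a sequence $\rho\to0$. By Fatou's lemma each blow-up limit is a {\it supersolution}, that is, a function $w\ge0$ in $L^p_{loc}$ with
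\begin{equation}
-\Delta w\ge w^p\tag{1.3}
\end{equation}
in the sense of distributions. Under (1.2) there is equality in (1.3), and the classification in \cite{CGS} applies. We show that in general nothing more than (1.3) can be said, and we find exactly when equality is forced.

For $\alpha=k+\gamma$ with $k$ an integer and $0<\gamma\le1$, write $C^\alpha$ for $C^{k,\gamma}$. Set
$$
\alpha_n=\frac{n-2}2\quad\text{for }3\le n\le6,\qquad \alpha_n=\infty\quad\text{for }n\ge7,\qquad
\mathcal K_n=\bigcap_{\beta<\alpha_n}C^\beta(\R^n).
$$
Thus the members of $\mathcal K_n$ are smooth on all of $\R^n$ when $n\ge7$.

\begin{statement}{Theorem 1.4}
{\rm(i)} For every $n\ge3$ there are a positive $K\in\mathcal K_n$ with $K(0)=1$, and a smooth positive solution of {\rm(1.1)} in $\R^n\setminus\{0\}$, such that every supersolution on $\R^n\setminus\{0\}$ is one of its blow-up limits. For any given $\alpha<\alpha_n$, the norm $\|K-1\|_{C^\alpha(\R^n)}$ can be made arbitrarily small. If $n\ge7$, then $K-1$ vanishes to infinite order at $0$.

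{\rm(ii)} Let $3\le n\le6$, and let $K$ be of class $C^{(n-2)/2}$ near $0$ with $K(0)=1$. Then every blow-up limit of a positive solution of {\rm(1.1)} in a punctured ball is zero, a standard bubble or a Delaunay--Fowler solution.
\end{statement}

Part (i) is derived from the following approximation theorem, which is our main result.

\begin{statement}{Theorem 1.5}
Let $w$ be a positive continuous supersolution in an open set $\Omega\subset\R^n$, $n\ge3$. Let $\eps:\Omega\to(0,1)$ be continuous, and let $\eps_0>0$, $0<\alpha<\alpha_n$ and $1\le s<p$. Then there is $K\in\mathcal K_n$, smooth in $\Omega$ and equal to one outside $\Omega$, with $\|K-1\|_{C^\alpha(\R^n)}\le\eps_0$ and $|K-1|\le\eps$ in $\Omega$, for which {\rm(1.1)} has a smooth solution $u$ in $\Omega$ satisfying
\begin{equation}
u\ge(1-\eps)w\quad\text{in }\Omega,\qquad\int_\Omega\frac{|u-w|^s}{\eps}\,dx\le1.\tag{1.6}
\end{equation}
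\end{statement}

Since $\eps$ may decay at any rate near $\partial\Omega$, the function $w$ is an asymptotic profile of $u$ there. In a punctured ball we may take a small multiple of $|x|^{-\gamma}$ with $0<\gamma<m$. We may also take a small multiple of $|x|^{-m}\phi(x/|x|)$, for any $\phi$ which is $C^2$-close to one. This gives metrics which are complete at the puncture and have a non-radial profile.

The exponent $\alpha_n$ cannot be improved, and neither can the dimension seven.

\begin{statement}{Theorem 1.7}
Let $3\le n\le6$ and let $\Omega$ be connected. Let $u_j$ be positive $C^2$ solutions of {\rm(1.1)} in $\Omega$ with coefficients $K_j\to1$ in $C^{(n-2)/2}_{loc}(\Omega)$. If $u_j\to w\not\equiv0$ in $L^1_{loc}(\Omega)$, then $u_j\to w$ in $C^2_{loc}(\Omega)$, and $-\Delta w=w^p$.
\end{statement}

Theorem 1.7 is close to the estimates in \cite{CL1,Z,TZ2}. We include a short proof in the form we need. On the sphere, the proof of Theorem 1.5 gives the following statement, which by Theorem 1.7 is false for $n\le6$.

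\begin{statement}{Corollary 1.8}
Let $n\ge7$ and $1\le s<p$. Let $g$ be a smooth metric on $S^n$, conformal to the round one, with scalar curvature at least one. Then there are smooth positive functions $\phi_j\to1$ in $L^s(S^n)$ such that the scalar curvatures of $\phi_j^{4/(n-2)}g$ converge to one in $C^\infty(S^n)$.
\end{statement}

This may be compared with Lohkamp's theorem \cite{Loh} that scalar curvature can be lowered by $C^0$-small changes of the metric. Here the conformal class is fixed, and the lost curvature is carried away by bubbles.

The construction has two steps. An obstacle problem first moves the measure $-\Delta w-w^p$ onto small disjoint spheres (section 2). On each sphere this measure is then replaced by about $\delta^{-m}$ bubbles of size $\delta$ (section 3). One can adjust $K$ separately at each bubble, in the spirit of \cite{Leung,T2}. This costs $\delta^{m-\beta}$ in $C^\beta$, and settles the case $n\le6$ (section 7). For $n\ge7$ we instead hold all the bubbles on one sphere in equilibrium with a single polynomial $K$ close to one. Their number, sizes and positions are found by maximizing a reduced energy (sections 4 and 5). The pieces are assembled in section 6.

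Solutions of (1.1) with an unbounded number of bubbles appear in \cite{CL3,WY,LWX}, in symmetric or periodic arrangements. We use the finite dimensional reduction, as in \cite{Rey,WY}. Maximizing over many spikes, and comparing energies after adding one, are ideas from the subcritical problems in \cite{LNW,AWZ,CPS}. The link between point charges and an obstacle problem is classical for Coulomb gases \cite{Serfaty}. The new feature is that the bubbles together carry a prescribed positive measure, so that the weak limit is no longer a solution.

\section*{2. \ Supersolutions with defect on small spheres}

Write $B_\rho(x)$ for open balls, $B_\rho=B_\rho(0)$, $B=B_2$ and $S=\partial B_1$. Superharmonic functions are identified with their lower semicontinuous representatives, and we use standard potential theory \cite{AG}. If $w\ge0$ is superharmonic in $B_R$, $R>1$, and $w\ge b$ a.e.\ in $B_1$, the minimum principle gives
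\begin{equation}
w(x)\ge b\,\min\Big\{1,\ \frac{|x|^{2-n}-R^{2-n}}{1-R^{2-n}}\Big\}\qquad\text{in }B_R.\tag{2.1}
\end{equation}
The {\it defect} of a supersolution $w$ is the measure $\mu_w=-\Delta w-w^p$. Our local model is a supersolution $w$ in $B_3$ such that, for some $b>0$,
\begin{equation}
w\le2b\ \text{ in }B_3,\qquad w\ge b\ \text{ in }B_1,\qquad\supp\mu_w\subset\{x\in S:\ w(x)=b\}.\tag{2.2}
\end{equation}
Such a function is smooth off $S$, and $w\ge2^{-n}b$ on $\bar B$ by (2.1). Most of the paper is devoted to the next result, which is proved in section 5 for $n\ge7$ and in section 7 for $n\le6$.

\begin{statement}{Proposition 2.3}
There is $b_0=b_0(n)\in(0,1)$ with the following property. If $w$ satisfies {\rm(2.2)} with $b\le b_0$, then there is a sequence of smooth positive pairs $(u_\delta,K_\delta)$ solving {\rm(1.1)} in $B$ such that $K_\delta\to1$ in $C^\beta(B)$ for all $\beta<\alpha_n$, and $u_\delta\to w$ in $L^s(B)$ for all $s<p$ and in $C^\infty_{loc}(B\setminus S)$.
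\end{statement}

Any continuous supersolution is close to one built from such models.

\begin{statement}{Lemma 2.4}
Let $\Omega$, $w$ and $\eps$ be as in Theorem {\rm1.5}. There are a locally finite family of disjoint balls $B_{3\rho_i}(x_i)\Subset\Omega$ and a supersolution $w_1$ with
$$(1-\eps/2)w\le w_1\le w,$$
such that the defect of $w_1$ is carried by the spheres $\partial B_{\rho_i}(x_i)$, and each function $\rho_i^mw_1(x_i+\rho_i\,\cdot)$ satisfies {\rm(2.2)} with some $b\le b_0$.
\end{statement}

\begin{pf}
Choose a continuous function $0<R(x)\le\frac12\min\{1,\operatorname{dist}(x,\partial\Omega)\}$ such that
$$|w-w(x)|\le\tfrac14\eps(x)w(x)\quad\text{on }B_{R(x)}(x).$$
Choose locally bounded integers $k(x)$ with $(1-9^{-n})^{k(x)}\le\eps(x)/4$. Let $\rho$ be a positive function on $\Omega$, with Lipschitz constant at most $1/100$, such that $\rho^mw\le b_0$ and $\rho(y)\le R(x)/(9k(x))$ whenever $|y-x|<R(x)$. It exists because these upper bounds are locally bounded away from zero.

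Take a maximal disjoint family of balls $B_{3\rho_i}(x_i)$ with $\rho_i=\rho(x_i)$. It is locally finite. By maximality, every ball $B_{8\rho(y)}(y)$ contains some $B_{\rho_i}(x_i)$, which fills at least the fraction $9^{-n}$ of it.

Let $b_i=\inf_{B_{\rho_i}(x_i)}w$. Let $\mathcal F$ be the set of supersolutions $v\le w$ with $v\ge b_i$ on $B_{\rho_i}(x_i)$ for all $i$. It contains $w$ and is compact in $L^1_{loc}$. Let $w_1$ minimize $\int v\varphi$ over $\mathcal F$, where $\varphi>0$ is a continuous weight with $\int w\varphi<\infty$. By (2.1), $w_1\ge b_i$ on the closed $i$-th ball. The inequality is strict in the open ball, since $-\Delta w_1>0$ there.

Suppose that $x$ lies outside all the closed balls, or lies in the $i$-th one and $w_1(x)>b_i$. In a small ball $D$ around $x$, subtract from $w_1$ the Green potential of $\mu_{w_1}|_D$. The new function $\tilde w$ satisfies $-\Delta\tilde w\ge w_1^p\ge\tilde w^p$ in $\Omega$, and $\tilde w\ge\inf_{\partial D}w_1$ in $D$. So $\tilde w\in\mathcal F$, and minimality gives $\mu_{w_1}(D)=0$. Also $w_1\le w\le2b_i$ on $B_{3\rho_i}(x_i)$. Thus (2.2) holds after rescaling, with $b=\rho_i^mb_i\le b_0$.

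Finally fix $x$. The function $\psi=\big((1-\eps(x)/4)w(x)-w_1\big)_+$ is subharmonic and at most $w(x)$. It vanishes on each $B_{\rho_i}(x_i)$ contained in $B_{R(x)}(x)$. Hence
$$\psi(y)\le(1-9^{-n})\sup_{B_{8\rho(y)}(y)}\psi\qquad\text{whenever }B_{8\rho(y)}(y)\subset B_{R(x)}(x).$$
Iterating $k(x)$ times gives $\psi(x)\le\eps(x)w(x)/4$, which is the required lower bound.
\end{pf}

\section*{3. \ Configurations of standard bubbles}

Fix $w$ satisfying (2.2), with $b\le1$. Let $G$ be the Dirichlet Green operator of $-\Delta$ in $B$, and let $H$ be the harmonic function in $B$ with the boundary values of $w$. Then
$$2^{-n}b\le H\le2b,\qquad w=H+G(w^p+\mu_w).$$

Let $U(y)=[n(n-2)]^{m/2}(1+|y|^2)^{-m}$, so that $-\Delta U=U^p$. Put $A=\int U^p$ and $L=-\Delta-pU^{p-1}$. Let $Z_0,Z_1,\dots,Z_n$ be the derivatives of $\lambda^{-m}U((y-\xi)/\lambda)$ in $\lambda,\xi^1,\dots,\xi^n$ at $\lambda=1$, $\xi=0$. We use the known nondegeneracy of $U$ \cite{Rey,BE}: {\it every solution of $L\psi=0$ in $\R^n$ which tends to zero at infinity is a linear combination of the $Z_l$.} (Such a solution is $O(|y|^{2-n})$, and so has finite energy.) Fix $\omega_0,\dots,\omega_n\in C_c^\infty(B_1)$ such that $(\int\omega_lZ_k)$ is the identity matrix.

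Two constants $T,M\ge1$, depending only on $n$, are fixed in sections 5 and 7. The letter $C$ denotes constants depending only on $n$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $\delta\to0$ with $b$ fixed. They are uniform in all other parameters, including the number of bubbles. Put
$$q=\delta^m,\qquad r=\frac14\Big(\frac q{Mb}\Big)^{1/(n-2)},\qquad\eta=\frac\delta r,$$
so that $r\to0$ and $\eta\to0$. In sections 3--5 the coefficient is
\begin{equation}
K=1-\tau\kappa,\qquad\kappa(x)=\tfrac14(|x|^2-1)^2,\qquad
\tau=\begin{cases}b\,\delta^{m-2}&\text{if }n\ge7,\\0&\text{if }n\le6.\end{cases}\tag{3.1}
\end{equation}
Observe that $\tau\to0$, because $m>2$ when $n\ge7$.

A {\it configuration} is a finite, possibly empty, family $a=\{(\zeta_j,t_j)\}_{j=1}^N$ in $S\times[1/T,T]$ such that
\begin{equation}
\sum_{i\ne j}q\,|\zeta_i-\zeta_j|^{2-n}\le Mb\qquad\text{for every }j.\tag{3.2}
\end{equation}
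In particular $Nq\le Cb$. Given also $\sigma\in[-1,1]^N$, put $\xi_j=(1+\delta\sigma_j)\zeta_j$ and $\lambda_j=t_j\delta$. With $y=(x-\xi_j)/\lambda_j$, define
$$U_j=\lambda_j^{-m}U(y),\qquad\omega_{jl}=\lambda_j^{-m-2}\omega_l(y),\qquad P_j=G(U_j^p).$$
Then $U_j$ is comparable to $q(\delta+|x-\zeta_j|)^{2-n}$. Moreover $0\le U_j-P_j\le Cq$ in $B$, and $\|\omega_{jl}\|_{L^1}\le Cq$.

The balls $Q_j=B_r(\zeta_j)$ are called the {\it cores}, and we set $X=B\setminus\bigcup Q_j$. By (3.2) the doubled cores are disjoint, and the total volume of the cores is $o(1)$. If $\zeta_j$ is a center nearest to $x$, then $|x-\zeta_i|\ge\frac12|\zeta_i-\zeta_j|$ for all $i$. Therefore
\begin{equation}
\sum_{i\ne j}U_i\le Cb\le C^2U_j\quad\text{on }Q_j,\qquad\sum_iU_i\le Cb\quad\text{on }X.\tag{3.3}
\end{equation}

All the errors in the cores are measured by one weight. On $Q_j$ set
$$\Theta=\delta^{1/2}(\delta+|x-\zeta_j|)^{-5/2},\qquad W=pU_j^{p-1},$$
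and set $\Theta=W=0$ on $X$. On $Q_j$ we have $b/U_j\le C(\delta+|x-\zeta_j|)/r$ and $\kappa\le C|x-\zeta_j|^2$. It follows that
\begin{equation}
b^{p-1}+U_j^{p-1}+q|\omega_{jl}|\le C\Theta,\qquad bU_j^{p-2}\le C\eta\Theta,\qquad\tau\kappa U_j\le Cb\qquad\text{on }Q_j.\tag{3.4}
\end{equation}
With $\zeta_j$ again a center nearest to $x$,
\begin{equation}
\int_{Q_i}\Theta\le C\eta^{1/2}r^{n-2}=o(q),\qquad
G\Theta(x)\le C\Big(1+\frac{|x-\zeta_j|}\delta\Big)^{-1/2}+C\eta^{1/2}.\tag{3.5}
\end{equation}
Indeed, the first term in the bound for $G\Theta$ comes from $Q_j$. The other cores contribute at most $C\eta^{1/2}\sum_{i\ne j}r^{n-2}|\zeta_i-\zeta_j|^{2-n}$, and (3.2) applies.

For finite arrays, $|\cdot|$ denotes the maximum norm.

\begin{statement}{Lemma 3.6}
Let $\delta$ be small. For $h\in C(\bar B)$ and $e=(e_{jl})$ there is a unique pair $v\in C(\bar B)$, $c=(c_{jl})$ with
$$v=G\Big(Wv+\sum c_{jl}\omega_{jl}\Big)+h,\qquad\int\omega_{jl}v=q\,e_{jl}.$$
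It satisfies $\|v\|_\infty+|c|/q\le C(\|h\|_\infty+|e|)$.
\end{statement}

\begin{pf}
The system is Fredholm of index zero, so it suffices to prove the estimate when $\eta$ and $r$ are below a dimensional constant. Suppose it fails. Then there is a sequence, along which $b$ may vary, with
$$\eta,\ r\to0,\qquad\|h\|_\infty+|e|\to0,\qquad\|v\|_\infty+|c|/q=1.$$
By (3.4), $|v-h|\le CG\Theta$. So by (3.5) there is an index $j$ such that either $|c_{jl}|\ge q/2$ for some $l$, or $|v|\ge1/2$ at a point within $C\delta$ of $\zeta_j$.

Along a subsequence, $(v-h)(\xi_j+\lambda_jy)\to\psi(y)$ in $C^1_{loc}(\R^n)$ and $\lambda_j^{-m}c_{jl}\to\bar c_l$. The pair $(\psi,\bar c)$ is not zero, and
$$L\psi=\sum_l\bar c_l\omega_l,\qquad\int\omega_l\psi=0,\qquad|\psi|\le C(1+|y|)^{-1/2}.$$
Test the equation with $Z_k$, cut off at a radius $R$. The error is $O(R^{-1/2})$, so $\bar c_k=0$ for all $k$. Nondegeneracy and the constraints then give $\psi=0$, a contradiction.
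\end{pf}

For $g\in L^\infty(B)$ and $e=(e_{jl})$ we now consider the nonlinear system
\begin{equation}
u=H+G\Big(Ku_+^p+g+\sum c_{jl}\omega_{jl}\Big),\qquad\int\omega_{jl}(u-U_j)=q\,e_{jl}.\tag{3.7}
\end{equation}
We write $u=H+\sum P_j+v$. A dot denotes the derivative along a variation of the data.

\begin{statement}{Lemma 3.8}
There is $C_0=C_0(n)$ with the following property. Let $\Lambda\ge0$, let $b$ be small in terms of $n$ and $\Lambda$, and let $\delta$ be small. If $\|Gg\|_\infty+|e|\le\Lambda b$, then {\rm(3.7)} has exactly one solution with $\|v\|_\infty\le C_0(1+\Lambda)b$. It satisfies
$$\|v\|_\infty+|c|/q<C_0(1+\Lambda)b,$$
and is a $C^1$ function of $(\xi_j,\lambda_j)$, $g$ and $e$. Moreover:

{\rm(a)} if only $g$ and $e$ vary, then $\|\dot u\|_\infty\le C(\|G\dot g\|_\infty+|\dot e|)$;

{\rm(b)} if $g=0$, $e=0$ and only $\sigma$ varies, with $|\dot\sigma|\le1$, then $\|\dot v\|_\infty+|\dot c|/q\le Cb$.
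\end{statement}

\begin{pf}
Put $f(v)=Ku_+^p-\sum U_j^p$. By (3.3), $|u-U_j-v|\le Cb$ on $Q_j$ and $|u-v|\le Cb$ on $X$. So the system reads
$$v=G\Big(f(v)+g+\sum c_{jl}\omega_{jl}\Big),\qquad\int\omega_{jl}v=q(e_{jl}+e^0_{jl}),$$
where $|e^0|\le Cb$ and $e^0$ does not depend on $v$.

Let $\|v\|_\infty\le\ell b$. On $Q_j$ we have $|u_+^{p-1}-U_j^{p-1}|\le C_\ell\,bU_j^{p-2}$. This follows from the mean value theorem where $U_j\ge2|u-U_j|$, and elsewhere $U_j$ is comparable to $b$. With (3.4) we obtain
\begin{equation}
|f(0)|\le C(b\Theta+b^p),\qquad|f'(v)-W|\le C_\ell\big(b^{p-1}+(\eta+\tau)\Theta\big).\tag{3.9}
\end{equation}
Apply Lemma 3.6 with $h=G(f(v)-Wv+g)$. This defines a map of $v$ whose value at $0$ has norm at most $C(1+\Lambda)b$. Its Lipschitz constant on the ball of radius $\ell b$ is at most $C_\ell(b^{p-1}+\eta+\tau)$. Take $C_0=3C$ and $\ell=C_0(1+\Lambda)$, and then $b$ and $\delta$ so small that the Lipschitz constant is at most $1/2$. The contraction principle gives existence, uniqueness and the bound.

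For the same reason, the linearization of the system is invertible and obeys the estimate of Lemma 3.6. The implicit function theorem in $C(\bar B)$ gives the $C^1$ dependence and (a).

For (b), note that
$$|\dot U_j|\le CU_j,\qquad|\dot P_j|\le CP_j,\qquad|\dot U_j-\dot P_j|\le Cq,\qquad q|\dot\omega_{jl}|\le C\Theta1_{Q_j}.$$
The derivative of $f$ at fixed $v$ is $pKu_+^{p-1}\sum\dot P_i-p\sum U_i^{p-1}\dot U_i$. On $Q_j$ we have $|Ku_+^{p-1}-U_j^{p-1}|U_j\le Cb\Theta$, so this derivative is bounded by $C(b\Theta+b^p)$. The same bound holds for $\sum c_{jl}\dot\omega_{jl}$. Differentiating the constraints gives $|\int\omega_{jl}\dot v|\le Cbq$. The linear estimate now yields (b).
\end{pf}

Denote by $u_{a,\sigma}$ the solution with $g=0$, $e=0$, given by the case $\Lambda=0$. For $u=u_{a,\sigma}$ we have $|c|\le Cbq$ and
\begin{equation}
|u|\le Cb\ \text{ on }X,\qquad|u-U_j|\le Cb\ \text{ and }\ |Ku_+^p-U_j^p|\le Cb\Theta\ \text{ on }Q_j.\tag{3.10}
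\end{equation}
Write $[\zeta]$ for the unit mass at $\zeta$.

\begin{statement}{Lemma 3.11}
Let $b$ be small. Suppose that $\delta\to0$ and $A\sum\lambda_j^m[\zeta_j]\rightharpoonup\mu$ along a sequence of configurations. Then, for any choice of $\sigma$, the functions $u=u_{a,\sigma}$ converge in $L^s(B)$ for all $s<p$. The limit is the unique solution $u_\mu$ of
$$u_\mu=H+G(u_\mu^p+\mu),\qquad0<u_\mu\le Cb.$$
Moreover $Ku_+^p\rightharpoonup u_\mu^p+\mu$ as measures.
\end{statement}

\begin{pf}
By (3.10) and (3.5), $\int_{Q_j}Ku_+^p=A\lambda_j^m+o(q)$. Hence the part of $Ku_+^p$ in the cores converges to $\mu$. The term $\sum c_{jl}\omega_{jl}$ has $L^1$ norm $O(Nq^2)=o(1)$. So $u$ is bounded in $L^p$ and $\Delta u$ is bounded in $L^1$. A subsequence converges a.e.\ and in $L^s$ for $s<p$. On $X$ we pass to the limit by bounded convergence, and obtain the stated equation.

The difference $D$ of two solutions satisfies $\|D\|_\infty\le Cb^{p-1}\|D\|_\infty$. So the solution is unique when $b$ is small, and the whole sequence converges.
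\end{pf}

The same uniqueness shows that $w=u_{\mu_w}$.

\section*{4. \ The energy of one more bubble}

In this section and the next, $n\ge7$, so that $p<2$ and $m>2$. Define
$$I(u)=\frac12\int_B|\nabla(u-H)|^2-\frac1{p+1}\int_BKu_+^{p+1},\qquad F(a,\sigma)=I(u_{a,\sigma}).$$
The function $F$ depends only on the parameters $(\xi_j,\lambda_j)$, and is $C^1$ in them. Put
$$E_0=\frac1n\int U^{p+1},\qquad A_1=\frac1{p+1}\int y_1^2U^{p+1},\qquad A_2=\frac1{p+1}\int U^{p+1}.$$

Let $\chi_j\in C_c^\infty(Q_j)$ be a standard cut-off function, equal to one on $B_{r/2}(\zeta_j)$ and independent of $\sigma$. Under the substitution $x=\zeta_j+\delta y$ we have $\delta^{-2}\kappa\to(y\cdot\zeta_j)^2$ and $\delta^{-2}\kappa\le C|y|^2$. Since $\tau\delta^2=bq$, dominated convergence gives
\begin{equation}
\frac\tau{p+1}\int\chi_j\kappa U_j^{p+1}=bq\big(A_1t_j^2+A_2\sigma_j^2+o(1)\big).\tag{4.1}
\end{equation}
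This may be differentiated twice in $\sigma_j$. It also holds with $1_B$ in place of $\chi_j$.

\begin{statement}{Lemma 4.2}
{\rm(a)} At a critical point of $F$ in all the variables $(\xi_j,\lambda_j)$, every $c_{jl}$ vanishes.

{\rm(b)} The function $F(a,\cdot)$ has a unique minimum point $\sigma(a)$ in $[-1,1]^N$, and $|\sigma(a)|=o(1)$.
\end{statement}

\begin{pf}
Let $u=u_{a,\sigma}$, and let $D$ be a derivative in the parameters of the $j$-th bubble. We have $I'(u)=\sum c_{il}\omega_{il}$. Differentiating the constraints in (3.7), we find
\begin{equation}
DF=\sum_lc_{jl}\Big(\int\omega_{jl}\,DU_j-\int(u-U_j)\,D\omega_{jl}\Big).\tag{4.3}
\end{equation}
As $D$ runs through $\lambda_j\partial_{\lambda_j}$ and the $\lambda_j\partial_{\xi_j^k}$, the first integrals form the identity matrix and the second ones are $O(q)$. This proves (a).

Now take $D=\partial_{\sigma_j}$, and put $Y=\partial_{\sigma_j}U_j$ and $z=u-U_j$. Dots refer to any variation of $\sigma$ with $|\dot\sigma|\le1$. By Lemma 3.8, $|z|+|\dot z|\le Cb$ on $Q_j$ and $|c|+|\dot c|\le Cbq$. So the second part of (4.3) is $O(q^2)$, together with its derivative.

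The first part equals $\int\chi_jY(-\Delta u-Ku_+^p)$. As $(-\Delta-pU_j^{p-1})Y=0$, this is
\begin{equation}
\tau\int\chi_j\kappa U_j^pY-\int z\,(Y\Delta\chi_j+2\nabla\chi_j\cdot\nabla Y)-\int\chi_jYJ,\tag{4.4}
\end{equation}
where $J=K(u_+^p-U_j^p)-pU_j^{p-1}z$. The first term of (4.4) is the $\sigma_j$-derivative of (4.1). For the others, note that
$$\dot J=p\dot z\,\big(Ku_+^{p-1}-U_j^{p-1}\big)+p\dot U_j\,\big(K(u_+^{p-1}-U_j^{p-1})-(p-1)U_j^{p-2}z\big).$$
Use Taylor's formula where $U_j\ge2|z|$, the comparability of $U_j$ and $b$ elsewhere, and $\tau\kappa U_j\le Cb$. Since $p<2$, this gives
$$|J|+|\dot J|\le Cb^2U_j^{p-2}\le Cb^p\qquad\text{on }Q_j.$$
Also $Y$ and $\dot Y$ are bounded by $Cq\delta(\delta+|x-\zeta_j|)^{1-n}$, and their gradients by $Cq\delta(\delta+|x-\zeta_j|)^{-n}$. So the last two terms of (4.4) are $O(q\eta)$ and $O(q\delta r)$, together with their derivatives. We conclude that
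$$\partial_{\sigma_j}F=bq\big(2A_2\sigma_j+\varrho_j(\sigma)\big),\qquad|\varrho|+|\dot\varrho|=o(1).$$
A minimum point is therefore interior. It is a fixed point of $\sigma\mapsto-\varrho(\sigma)/(2A_2)$, which is a contraction in the maximum norm. This proves (b).
\end{pf}

Put
$$u_a=u_{a,\sigma(a)},\qquad\bar F(a)=F(a,\sigma(a)),\qquad\Psi(t,V)=A_1t^2-AVt^m.$$
The total energy involves a number of bubbles of order $1/q$. The key point is that the contribution of a single one can nevertheless be found up to $o(q)$.

\begin{statement}{Lemma 4.5}
Let $a^+=a\cup\{(\zeta_0,t_0)\}$ be a configuration. Then
\begin{equation}
\bar F(a^+)-\bar F(a)=E_0+bq\,\Big[\Psi\big(t_0,\,u_a(\zeta_0)/b\big)+o(1)\Big].\tag{4.6}
\end{equation}
\end{statement}

\begin{pf}
Fix $\sigma\in[-1,1]^N$ and $\sigma_0\in[-1,1]$, and write $u=u_{a,\sigma}$. The cores, $X$ and $\Theta$ refer to $a^+$. Put $d_0=b$ and $d_j=q|\zeta_0-\zeta_j|^{2-n}$ for $j\ge1$. Then $\sum d_j\le Cb$, and $U_0\le Cd_j$ on $Q_j$ for $j\ge1$.

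{\it Step 1: the energy of $u+P_0$.} By (3.7),
$$I(u+P_0)-I(u)=\sum c_{jl}\int\omega_{jl}P_0+\frac12\int U_0^pP_0-\frac1{p+1}\int KP_0^{p+1}-\int KP_0^pu-\int K\mathcal E,$$
where
$$\mathcal E=\frac{(u+P_0)_+^{p+1}-u_+^{p+1}-P_0^{p+1}}{p+1}-u_+^pP_0-P_0^pu.$$
The first term is $O(q^2\sum d_j)=O(q^2)$. By (4.1), the next two add up to
$$E_0+bq\big(A_1t_0^2+A_2\sigma_0^2+o(1)\big).$$

As $p<2$, Taylor's formula gives $|\mathcal E|\le C\min\{|u|^pU_0,\ |u|U_0^p\}$. We have $\int_{Q_j}U_j\le Cqr^2$ for all $j\ge0$, so $\int_{Q_0}|\mathcal E|=o(q)$. Outside $Q_0$, (3.10) gives
$$\int_{B\setminus Q_0}|u|\,U_0^p\le Cb\int_{B\setminus Q_0}U_0^p+C\sum_{j\ge1}d_j^p\,qr^2=O(q\eta^2+qr^2)=o(q).$$
On the doubled core $B_{2r}(\zeta_0)$, both $u$ and $\Delta u$ are bounded by $Cb$. Hence $|\nabla u|\le Cb/r$ on $Q_0$. It follows that $\int KP_0^pu=A\lambda_0^mu(\zeta_0)+o(q)$. Altogether,
\begin{equation}
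I(u+P_0)-F(a,\sigma)=E_0+bq\,\Big[\Psi\big(t_0,u(\zeta_0)/b\big)+A_2\sigma_0^2+o(1)\Big].\tag{4.7}
\end{equation}

{\it Step 2: passing to the solution for $a^+$.} The function $u+P_0$ solves (3.7) for $(a^+,\sigma,\sigma_0)$, with the same $v$, with $c_{0l}=0$, and with the data
$$g=g^*:=U_0^p+Ku_+^p-K(u+P_0)_+^p,\qquad e=e^*,\quad|e^*_{jl}|\le Cd_j\quad(j\ge0).$$
By (3.4) and (3.10),
$$|g^*|\le Cd_j\Theta\ \text{ on }Q_j\quad(j\ge0),\qquad|g^*|\le Cb^{p-1}U_0\le Cb^p\ \text{ on }X.$$
In particular $\|G|g^*|\|_\infty+|e^*|\le\Lambda b$ with $\Lambda=\Lambda(n)$. We take $b_0$ so small that Lemma 3.8 applies with this $\Lambda$.

Split $g^*=g_1+g_2$, where $g_1$ is the part in the cores and $g_2$ the part in $X$. By (3.5), $\|g_1\|_{L^1}=o(q)$. The function $g_2$ is bounded and $\|g_2\|_{L^1}=O(q)$, so $\|Gg_2\|_\infty=o(1)$.

Move the data linearly from $(g^*,e^*)$ to $(g_1,e^*)$, and then to $(0,0)$. The solution $\tilde u$ of (3.7) moves from $u+P_0$ to $u_{a^+,(\sigma,\sigma_0)}$, and
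$$\dot I=\int g\,\dot{\tilde u}+q\sum c_{jl}\,\dot e_{jl}.$$
We use Lemma 3.8(a). On the first segment, $\|g\|_{L^1}=O(q)$, $\|\dot{\tilde u}\|_\infty=o(1)$ and $\dot e=0$. On the second, $\|g\|_{L^1}=o(q)$, $\|\dot{\tilde u}\|_\infty=O(1)$, and the last sum contributes $O(q^2\sum d_j)=O(q^2)$. So $I$ changes by $o(q)$. Thus (4.7) holds with $F(a^+,(\sigma,\sigma_0))$ in place of $I(u+P_0)$.

{\it Step 3: minimizing in $\sigma$.} The choice $(\sigma,\sigma_0)=(\sigma(a),0)$ gives the upper bound in (4.6). For the lower bound take $(\sigma,\sigma_0)=\sigma(a^+)$ and use $F(a,\sigma)\ge\bar F(a)$. Here $|\sigma-\sigma(a)|=o(1)$ by Lemma 4.2, so $u_{a,\sigma}(\zeta_0)=u_a(\zeta_0)+o(1)$ by Lemma 3.8(b).
\end{pf}

\section*{5. \ Filling the sphere with bubbles}

We prove Proposition 2.3 for $n\ge7$. Since $m>2$, for each $V>0$ the function $\Psi(\cdot,V)$ has a unique maximum point in $(0,\infty)$. Fix $T$ so that these points lie in $(1/T,T)$ for all $V\in[2^{-n-1},2]$. Define
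$$\Psi_*(V)=\max_{1/T\le t\le T}\Psi(t,V)\qquad(V\in\R).$$
This function is decreasing, with slope at most $-AT^{-m}$.

Suppose that $a\cup\{(\zeta_0,t_0)\}$ is a configuration. By (3.2), the terms $c_{jl}\omega_{jl}$ in (3.7) contribute $O(q)$ to $u_a(\zeta_0)$. So
\begin{equation}
u_a(\zeta_0)=H(\zeta_0)+G\big(K(u_a)_+^p\big)(\zeta_0)+o(1).\tag{5.1}
\end{equation}
For small $\delta$ we have $u_a\ge U_j/2$ on $B_{\lambda_j}(\xi_j)$. On $B_{3/2}$ the Green function is comparable to $|x-y|^{2-n}$. Hence
\begin{equation}
u_a(\zeta_0)\ge2^{-n}b+\frac1{M_0}\sum_jq\,|\zeta_0-\zeta_j|^{2-n}-o(1),\tag{5.2}
\end{equation}
where $M_0$ depends on $n$ and $T$ {\it but not on $M$}. We fix $M=2^nM_0+2$.

For each small $\delta$, let $a$ maximize
\begin{equation}
\bar F(a)-N\big(E_0+bq\,\Psi_*(1)\big)\tag{5.3}
\end{equation}
among all configurations, {\it with any number $N$ of points}. The maximum exists, because $N$ is bounded and the configurations with a given $N$ form a compact set.

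\medskip
{\it Removing a bubble.} Let $a_j$ be $a$ with its $j$-th point removed, and put $V_j=u_{a_j}(\zeta_j)/b$. Comparing $a$ with $a_j$ by means of (4.6), we get $\Psi(t_j,V_j)\ge\Psi_*(1)-o(1)$. Therefore
\begin{equation}
V_j\le1+o(1).\tag{5.4}
\end{equation}
By (5.2), $V_j\ge2^{-n}-o(1)$ and
\begin{equation}
\sum_{i\ne j}q\,|\zeta_i-\zeta_j|^{2-n}\le M_0b<Mb.\tag{5.5}
\end{equation}
We may also replace $t_j$ by any other value in $[1/T,T]$. Then (4.6) gives $\Psi(t_j,V_j)\ge\Psi_*(V_j)-o(1)$. By the choice of $T$, it follows that $t_j\in(1/T,T)$.

So $a$ is an interior maximum point of $\bar F$ for its value of $N$. The minimum point $\sigma(a)$ is unique, so $\bar F$ is differentiable, with the same derivatives in $(\zeta_j,t_j)$ as $F$ has at $(a,\sigma(a))$. Hence $F$ is critical in $(\zeta_j,t_j,\sigma_j)$ for all $j$. These are local coordinates for $(\xi_j,\lambda_j)$. By Lemma 4.2(a),
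$$u_a=H+G\big(K(u_a)_+^p\big)\ge H>0.$$
Thus $u_\delta:=u_a$ is a smooth positive solution of (1.1) in $B$. Its coefficient $K_\delta=1-\tau\kappa$ converges to one with all derivatives.

Along a subsequence, $A\sum\lambda_j^m[\zeta_j]$ converges to a measure $\mu$ on $S$, and $u_\delta\to u_\mu$ by Lemma 3.11. It remains to show that $u_\mu=w$.

Let $x\in\supp\mu$, and choose indices $j=j(\delta)$ with $\zeta_j\to x$. The configurations $a_j$ have the same limit measure $\mu$. So $K(u_{a_j})_+^p\rightharpoonup u_\mu^p+\mu$, again by Lemma 3.11. The Green function is non-negative and lower semicontinuous. From (5.1) and (5.4) we obtain
\begin{equation}
u_\mu(x)\le\liminf u_{a_j}(\zeta_j)\le b\qquad\text{for }x\in\supp\mu.\tag{5.6}
\end{equation}

{\it Adding a bubble.} Let $\zeta_0\in S$ have distance at least $(q/b)^{1/(n-2)}$ from all the $\zeta_j$. The points of $S$ excluded by this condition have area $O(Nq^{(n-1)/(n-2)})=o(1)$.

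By (5.5), adding $\zeta_0$ raises each of the old sums in (3.2) to at most $(M_0+1)b$. Comparison with the nearest center shows that the new sum is at most $(1+2^{n-2}M_0)b$. So $a\cup\{(\zeta_0,t_0)\}$ is a configuration for every $t_0\in[1/T,T]$. Maximality and (4.6) give
$$\Psi_*\big(u_\delta(\zeta_0)/b\big)\le\Psi_*(1)+o(1),\qquad\text{that is,}\qquad u_\delta(\zeta_0)\ge b-o(1).$$
In $B_1$ the positive superharmonic function $u_\delta$ dominates the Poisson integral of its values on $S$. Hence $u_\mu\ge b$ a.e.\ in $B_1$. By (2.1),
\begin{equation}
u_\mu\ge b\qquad\text{everywhere on }S.\tag{5.7}
\end{equation}

{\it The limit.} The function $D=u_\mu-w$ is a difference of bounded Green potentials of finite measures, so it lies in $H^1_0(B)$. By (2.2), (5.6) and (5.7), $D\le0$ on $\supp\mu$ and $D\ge0$ on $\supp\mu_w$. Therefore
$$\int|\nabla D|^2=\int(u_\mu^p-w^p)D+\int D\,d\mu-\int D\,d\mu_w\le Cb^{p-1}\int D^2.$$
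For $b_0$ small, Poincar\'e's inequality gives $D=0$.

Away from $S$ we have $2^{-n}b\le u_\delta\le Cb$, so elliptic estimates give convergence in $C^\infty_{loc}(B\setminus S)$. This proves Proposition 2.3 for $n\ge7$.

\section*{6. \ Construction}

\begin{pf}[Proof of Theorem 1.5]
Choose a continuous function $0<\eps'\le\eps$ with $\int_\Omega(\eps'w)^s/\eps\le\frac12$. Apply Lemma 2.4 with $\eps'$. Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3/2}$.

For each $i$, apply Proposition 2.3 to $\hat w=\rho_i^mw_1(x_i+\rho_i\,\cdot)$, and set
$$\hat u=\chi u_\delta+(1-\chi)\hat w,\qquad\hat K=-\hat u^{-p}\Delta\hat u.$$
These functions are smooth in $B$. We have $\hat K=K_\delta$ on $B_{3/2}$ and $\hat K=1$ off $\supp\chi$. In between, $\hat u\to\hat w$ smoothly. So $\hat K-1$ has compact support and tends to zero in $C^\beta$ for every $\beta<\alpha_n$.

Scale back, and let $(u,K)$ be the resulting pair in $B_{2\rho_i}(x_i)$. Outside these balls put $u=w_1$ and $K=1$. Then $u$ is a smooth positive solution of (1.1) in $\Omega$.

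The parameter $\delta$ can be chosen independently in each ball. Let $\beta_i\uparrow\alpha_n$. In the $i$-th ball take $\delta$ so small that the following hold.
\begin{itemize}
\item We have $|K-1|\le\eps$, and the $C^\alpha$ and $C^{\beta_i}$ norms of $K-1$ are at most $2^{-i}\eps_0$.
\item The integral of $|u-w_1|^s/\eps$ over the ball is at most $2^{-i-1}$.
\item We have $u\ge(1-\eps')w$.
\end{itemize}
To see that the last condition can be met, note that $u_\delta$ is at least its mean over small balls of a fixed radius. On $\supp\chi$ these means converge uniformly to those of $\hat w$. Moreover $w_1\ge(1-\eps'/2)w$, and $w$ and $\eps'$ are continuous.

Now $K-1$ is a sum of functions in $C_c^\infty(\Omega)$, and the sum converges in $C^\beta(\R^n)$ for every $\beta<\alpha_n$. Since $(w-u)_+\le\eps'w$ and $(u-w)_+\le|u-w_1|$, we obtain (1.6).
\end{pf}

When $n\ge7$, the proof also shows that all derivatives of $K-1$ vanish on $\partial\Omega$.

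\begin{pf}[Proof of Corollary 1.8]
In stereographic coordinates, a fixed multiple of $g$ equals $w^{4/(n-2)}|dx|^2$, where $w$ is a supersolution on $\R^n$. In the proof of Lemma 2.4 keep only the finitely many balls with centers in $B_{R+1}$, where $R$ is large. Then $0<w_1\le w$ everywhere, and (2.2) holds in each retained ball. The lower bound for $w_1$ holds in $B_R$.

Construct $u$ and $K$ as above. Near infinity we have $K=1$ and $u=w_1\le w$, so the singularity at the pole is removable. Put $\phi=u/w$. The function $K-1$ is supported in finitely many balls, and can be made as small as we like in any $C^k(S^n)$. Taking $R$ large, and then $\eps$ and the parameters $\delta$ small, makes $\|\phi-1\|_{L^s(S^n)}$ arbitrarily small.
\end{pf}

\begin{pf}[Proof of Theorem 1.4(i)]
Use the cylindrical coordinates $t=-\ln|x|$, $\theta=x/|x|$, and put $v(t,\theta)=|x|^mw(x)$. Dilations become translations, and (1.3) becomes
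$$\mathcal Pv:=-\partial_t^2v-\Delta_\theta v+m^2v\ge v^p.$$
The set of these supersolutions is convex and invariant under $\R\times SO(n)$. Testing with a high power of a cut-off function shows that the integral of $v^p$ over $[t,t+1]\times S^{n-1}$ is at most $C$.

Average $v$ over the group against a smooth approximate identity, and then form a convex combination with a small positive constant. This shows that every supersolution is an $L^1_{loc}$ limit of smooth ones which are bounded together with their derivatives and satisfy
$$\inf v>0,\qquad\inf(\mathcal Pv-v^p)>0.$$
Choose a countable dense family of these. List it as $v_1,v_2,\dots$, with each member repeated infinitely often.

Let $\varphi(t)\in[0,1]$ have sufficiently small first and second derivatives. By convexity and the strict inequality, $\varphi v_i+(1-\varphi)v_{i+1}$ is a supersolution. The same holds for arbitrary translates of $v_i$ and $v_{i+1}$. So there are a smooth positive supersolution $v$ and numbers $t_i\to\infty$ with
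$$v(t_i+t,\theta)=v_i(t,\theta)\qquad\text{for }|t|\le i.$$
The set of blow-up limits of the corresponding $w$ is closed and contains every $v_i$. So it consists of all supersolutions.

Apply Theorem 1.5 to this $w$, with $\Omega=\R^n\setminus\{0\}$, $s=1$ and $\eps\le|x|^n$. By (1.6), $\rho^m(u-w)(\rho x)\to0$ in $L^1_{loc}(\R^n\setminus\{0\})$. Hence $u$ and $w$ have the same blow-up limits.
\end{pf}

\section*{7. \ The H\"older condition in dimensions three to six}

\begin{pf}[Proof of Proposition 2.3 for $n\le6$]
We use section 3 with $\tau=0$, $T=1$ and $\sigma=0$.

Let $x\in\supp\mu_w$ and let $\rho$ be small. Then $w(x)=b$, and by (2.1) the mean of $w$ over $\partial B_{2\rho}(x)$ is at least $b-Cb\rho$. The Riesz representation in this ball gives $\rho^{2-n}\mu_w(B_\rho(x))\le Cb\rho$. Hence $\mu_w$ has density at most $Cb$ with respect to the area measure of $S$.

Take a maximal $d$-separated subset of $S$, where $d^{n-1}=q/(C_1b)$ and $C_1=C_1(n)$ is large. Each fixed open set $D\subset S$ contains at least $\mu_w(D)/(Aq)$ of its points when $\delta$ is small. Divide $S$, up to a null set, into finitely many small open pieces $D$. Select $\lfloor\mu_w(D)/(Aq)\rfloor$ of the points in each piece. Refining the division slowly as $\delta\to0$, we get points $\zeta_j$ with
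$$Aq\sum[\zeta_j]\rightharpoonup\mu_w.$$
By the separation, the sums in (3.2) are at most $Cqd^{1-n}=CC_1b$. This fixes $M$.

Let $u_\delta=u_{a,0}$. By Lemma 3.11, $u_\delta\to w$ in $L^s(B)$ for $s<p$. For $|y|<2$, the function $\tilde u(y)=\delta^mu_\delta(\zeta_j+\delta y)$ satisfies
$$\tilde u=U+O(q),\qquad-\Delta\tilde u=\tilde u^p+\sum_lc_{jl}\omega_l.$$
So its derivatives of every order are bounded on $B_1$. Define
$$K_\delta=1+\sum_lc_{jl}\,\omega_l(y)\,\tilde u(y)^{-p}\quad\text{on }B_\delta(\zeta_j),\qquad K_\delta=1\quad\text{elsewhere.}$$
Since $|c|=O(\delta^m)$, we have $\|K_\delta-1\|_{C^\beta}=O(\delta^{m-\beta})\to0$ for $\beta<m$. Also $-\Delta u_\delta=K_\delta(u_\delta)_+^p$, so $u_\delta\ge H>0$. Smooth convergence away from $S$ follows as in section 5.
\end{pf}

\begin{pf}[Proof of Theorem 1.7]
The functions $u_j$ are superharmonic and $w\not\equiv0$. By the mean value inequality, they are bounded below by a positive constant on each compact set. In view of the Schauder estimates, it suffices to show that they are locally bounded above.

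Suppose not. By the usual selection of blow-up points and the classification in \cite{CGS}, there are, along a subsequence, local maximum points $x_j$ in a compact set and numbers $\lambda=\lambda_j\to0$ such that
$$\tilde u(y)=K_j(x_j)^{1/(p-1)}\lambda^mu_j(x_j+\lambda y)\to U\qquad\text{in }C^2_{loc}(\R^n).$$
We choose $\lambda$ so that $z=\tilde u-U$ satisfies $z(0)=0$ and $\nabla z(0)=0$. The function $\tilde u$ solves (1.1) with the coefficient $\tilde K(y)=K_j(x_j+\lambda y)/K_j(x_j)$. For some fixed $\rho,c>0$,
\begin{equation}
\tilde u\ge2c\lambda^m,\qquad|\tilde K-1-\gamma\cdot y|\le o(\lambda^m)\,|y|^m\qquad\text{for }|y|\le\rho/\lambda.\tag{7.1}
\end{equation}
Here $\gamma=\nabla\tilde K(0)$ if $n\ge5$, and $\gamma=0$ otherwise. In this proof $C$ denotes constants independent of $j$.

Fix $R$ so large that $L|y|^{-1/2}\ge\frac18|y|^{-5/2}$ for $|y|\ge R$. Then $L$ obeys the maximum principle on annuli outside $B_R$. Put
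$$\theta=\sup_{B_R}|z|+|\gamma|+\lambda^m.$$
Minimizing over the value of $\tilde u\ge0$, and using $m\le2$, we find
$$Lz=\tilde K\tilde u^p-U^p-pU^{p-1}(\tilde u-U)\ge(p-1)\big(1-\tilde K^{-1/(p-1)}\big)U^p\ge-C\theta(1+|y|)^{-n}.$$
This holds on the whole ball $|y|\le\rho/\lambda$, whatever other bubbles it contains. On its boundary $z\ge c\lambda^m$, since there $U=O(\lambda^{2m})$. Positive constants are subsolutions of $L$. The maximum principle therefore gives
\begin{equation}
z\ge c\lambda^m-C\theta|y|^{-1/2}\qquad\text{for }R\le|y|\le\rho/\lambda.\tag{7.2}
\end{equation}

Thus $z/\theta$ is bounded below and vanishes at $0$. It solves a linear equation whose coefficients and right hand side are locally bounded. By Harnack's inequality and (7.1), along a subsequence $z/\theta\to\psi$ in $C^1_{loc}$, $\gamma/\theta\to\bar\gamma$ and $\lambda^m/\theta\to\bar\theta$. The limits satisfy
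$$L\psi=(\bar\gamma\cdot y)U^p,\qquad\psi(0)=0,\quad\nabla\psi(0)=0,\qquad\sup_{B_R}|\psi|+|\bar\gamma|+\bar\theta=1,$$
and $\psi\ge c\bar\theta-C|y|^{-1/2}$ for $|y|\ge R$.

The spherical mean of $\psi$ is a regular radial solution of $L\bar\psi=0$ which vanishes at $0$. So it vanishes identically, and the lower bound forces $\bar\theta=0$. It also follows that the spherical means of $|\psi|$ are $O(|y|^{-1/2})$. By interior estimates, $\psi=O(|y|^{-1/2})$.

Testing the equation with $\partial_kU$ gives $\bar\gamma_k\int U^{p+1}=0$, so $\bar\gamma=0$. By nondegeneracy $\psi$ is a combination of the $Z_l$, and the conditions at $0$ give $\psi=0$. This contradicts the normalization.
\end{pf}

\begin{pf}[Proof of Theorem 1.4(ii)]
As $\rho\to0$, we have $K(\rho\,\cdot)\to1$ in $C^m_{loc}$. By Theorem 1.7, a non-zero blow-up limit is a positive solution of $-\Delta w=w^p$ in $\R^n\setminus\{0\}$. By \cite{CGS}, it is a standard bubble or a Delaunay--Fowler solution.
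\end{pf}

\noindent{\bf Remark 7.3.} The dimension enters through the function $\Psi(t,V)=A_1t^2-AVt^m$. A bubble of size $\delta$ interacts with a positive background at the order $\delta^m$, and with the second derivatives of $K$ at the order $\tau\delta^2$. The two can balance with $\tau\to0$ exactly when $m>2$, that is, when $n\ge7$.

\end{document}
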